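\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cube}{\{\pm1\}^n}
\newcommand{\W}{\mathrm{W}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\pdeg}{\mathrm{pdeg}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introtheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Fourier Tails and Real Probabilistic Degree]
{Fourier Tails and Bounded Independence for Functions of Low Real Probabilistic Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Probabilistic polynomials and random restrictions are the two classical tools for studying constant depth circuits, and Fourier concentration has traditionally come from the second. In this paper, we show that over the reals it follows from the first. Suppose a Boolean function agrees at each input, with probability at least $2/3$, with a random real polynomial of degree at most $d$. We prove that its total influence is $O(d^2)$, which is optimal and replaces an exponential bound, and that its Fourier weight above level $k$ decays exponentially in $k/d^2$. As a consequence, every such function satisfies a switching lemma for degree. Finally, we use Hilbert functions to extend Braverman's theorem on bounded independence to all functions having probabilistic polynomials of low degree and bounded magnitude.
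\end{abstract}

\maketitle

\section{Introduction}

Many lower bounds for circuits begin by replacing a Boolean function with a polynomial of low degree which computes it exactly on most inputs. The method is due to Razborov \cite{razborov} and Smolensky \cite{smolensky} over finite fields, and it was carried over to the reals by Beigel, Reingold and Spielman \cite{brs}, Tarui \cite{tarui}, and Aspnes, Beigel, Furst and Rudich \cite{abfr}. The complexity measure behind it is the probabilistic degree. For $f:\cube\to\{\pm1\}$, we let $\pdeg(f)$ be the least $d$ for which there is a random real polynomial $\bP$ of degree at most $d$ such that
\[
    \Pr[\bP(x)=f(x)]\geq \frac23 \qquad\text{for every } x\in\cube .
\]
Nothing is required of $\bP(x)$ when it is wrong. In particular, it may be so large that the Fourier coefficients of $\bP$ bear no resemblance to those of $f$.

Srinivasan and Venkitesh \cite{sv} raised the general problems of comparing $\pdeg(f)$ with the other complexity measures of Boolean functions, and of understanding how the real case differs from that of finite fields. In this paper, we solve the comparison problem for the total influence $\Inf(f)$, also called the average sensitivity. Over $\F_2$ there is no relation at all, since parity has degree $1$ and total influence $n$. Over the reals, we show

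\begin{introtheorem}
Let $f:\cube\to\{\pm1\}$ have $\pdeg(f)\leq d$, where $d\geq1$. Then $\Inf(f)=O(d^2)$, and for every $k$,
\[
    \sum_{|S|\geq k}\widehat f(S)^2\leq 132\exp\left(-\frac{k}{7500\,d^2}\right).
\]
\end{introtheorem}

The bound on the total influence is attained, up to a constant factor, by the parity of about $d^2/4$ variables. We have not seen it conjectured explicitly, and as far as we know two much weaker bounds were available. First, the results of Harsha and Srinivasan \cite{hs} and of Srinivasan and Venkitesh \cite[Lemma 14]{sv} bound the maximum sensitivity of $f$, and hence $\Inf(f)$, by $\exp(d^{2+o(1)})$. Any argument which passes through the maximum sensitivity must lose an exponential, because the OR of $n$ variables has probabilistic degree $O(\log n)$. Second, a recent preprint of OpenAI \cite{openai} shows that the sign of a polynomial of degree $d$ has total influence at most $8d\sqrt n$. After error reduction, this gives $\Inf(f)=O(d\sqrt n\log n)$. Here the dependence on $n$ cannot be removed by looking at signs alone, as the majority function shows.

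Exponentially decaying Fourier tails have many consequences, which Tal \cite{tal} has studied systematically. For example, we get

\begin{introtheorem}
Suppose $\pdeg(f)\leq d$, where $d\geq1$. If each variable is left free with probability $\rho$ and is otherwise fixed at random, then the restricted function has degree at least $t$ with probability at most $(C\rho d^2)^t$, where $C$ is an absolute constant.
\end{introtheorem}

We also get a pseudorandom generator for these functions. For circuits of bounded depth, we recover the theorem of Linial, Mansour and Nisan \cite{lmn} without using H\aa stad's switching lemma \cite{hastad}, although with a worse constant in the exponent than the one in \cite{tal}.

These results come from an inequality about a single polynomial. We show that if $f:\cube\to[-1,1]$ agrees with a polynomial of degree $d$ outside a fraction $\eta$ of the cube, then
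\[
    \sum_{|S|\geq k}\widehat f(S)^2\leq 2^{7+9d^2/k}\,\eta \qquad\text{for all } k\geq 3d .
\]
This is sharp apart from the two constants. It follows that a bounded function which is close in measure to a polynomial of degree $d$ is close in mean square to one of degree $O(d^2)$.

To prove the inequality, we write the operator of multiplication by $f$ as a matrix in the Fourier basis, and we look at a block whose rows and columns are far apart. Such a block kills every function vanishing on the errors of the polynomial, so it has small rank. Since $f$ is bounded, the block also has norm at most $1$. Together these facts bound the sum of the squares of its entries, and the entries are Fourier coefficients of $f$. The size of the polynomial on its errors never enters. Dimension counts of this general kind go back to \cite{smolensky, abfr}, and the passage from the rank of a block to the smoothness of $f$ is familiar from the theory of Hankel operators \cite{peller}. For related recent work, we refer to the correlation bounds of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{chlltv}, and to \cite{openai} and Grebennikov's paper \cite{grebennikov}, which bound the total influence of threshold functions and of rational functions.

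Lastly, we consider distributions of bounded independence. Braverman \cite{braverman} proved that they fool circuits of bounded depth, and Tal \cite{tal} and Harsha and Srinivasan \cite{hs} improved his parameters. These proofs use a probabilistic polynomial together with a second circuit which detects its errors, and they apply the theorem of Linial, Mansour and Nisan to the second circuit. We show that the polynomial suffices.

\begin{introtheorem}
Suppose $f$ has a probabilistic polynomial of degree at most $d$ whose values on the cube are at most $L$ in absolute value, where $d\geq1$ and $L\geq2$. Then $f$ is fooled with error $\eps$ by every $k$-wise independent distribution, for some
\[
    k=O\bigl(d^2\log L\,\log(2/\eps)\bigr).
\]
\end{introtheorem}

The point is that the set where a polynomial is not Boolean is the support of another polynomial. An inequality of Nie and Wang \cite{nie-wang} shows that such a set has a small Hilbert function in every degree, and this lets us construct a substitute for the second circuit.

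The rest of the paper is arranged as follows.

In section \ref{probabilistic}, we fix notation and recall two standard facts about probabilistic polynomials.

In section \ref{hilbert}, we collect what we need about Hilbert functions of subsets of the cube.

In section \ref{hilbert-schmidt}, we prove the inequality for a single polynomial.

In section \ref{tails}, we deduce the bounds on Fourier tails and total influence, and give applications.

In section \ref{independence}, we treat bounded independence.

\section{Probabilistic Polynomials}\label{probabilistic}

This section contains only standard material. We follow O'Donnell's book \cite{odonnell} for Fourier analysis.

Let $\mu$ be the uniform probability measure on $\cube$. Real functions on the cube carry the inner product $\langle f,g\rangle=\E_\mu[fg]$, with norm $\|\cdot\|$. The monomials $\chi_S=\prod_{i\in S}x_i$ for $S\subset[n]$ are an orthonormal basis, and $\chi_S\chi_U=\chi_{S\triangle U}$. We write $\widehat f(S)=\langle f,\chi_S\rangle$ and
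\[
    \W^{\geq k}(f)=\sum_{|S|\geq k}\widehat f(S)^2,
    \qquad
    \Inf(f)=\sum_S|S|\,\widehat f(S)^2 .
\]
If $f$ takes values in $\{\pm1\}$, the \textbf{total influence} $\Inf(f)$ is the expected number of neighbors of a random point at which $f$ takes the opposite value. We identify a polynomial with the function it defines on the cube. A polynomial of degree at most $d$ is then a combination of the $\chi_S$ with $|S|\leq d$.

A \textbf{probabilistic polynomial} for $f:\cube\to\{\pm1\}$ with error $\delta$ is a finitely supported random real polynomial $\bP$ such that $\Pr[\bP(x)\neq f(x)]\leq\delta$ for every $x$. Unless we say otherwise, the error is $1/3$. We say that $\bP$ has degree at most $d$ if every polynomial in its support does. Similarly, it has \textbf{magnitude} at most $L$ if every polynomial in its support is bounded by $L$ in absolute value on the cube. Working with $\{0,1\}$ in place of $\{\pm1\}$ would not change the degree, and would change the magnitude by at most a constant factor.

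The error can be reduced by a majority vote, even though wrong answers need not be Boolean.

\begin{lemma}[Harsha and Srinivasan {\cite[Theorem 1]{hs}}]\label{error-reduction}
Suppose $f$ has a probabilistic polynomial of degree at most $d$ and magnitude at most $L$, where $L\geq2$. Then for every integer $\ell\geq1$, it has one with error $2^{-\ell/12}$, degree at most $\ell d$ and magnitude at most $L^{2\ell}$.
\end{lemma}
\begin{proof}
Let $M$ be the multilinear polynomial computing majority on $\{\pm1\}^\ell$, with ties broken arbitrarily. Take $M(\bP_1,\dots,\bP_\ell)$, where the $\bP_i$ are independent copies of the given polynomial. The degree is at most $\ell d$. The absolute values of the coefficients of $M$ sum to at most $2^{\ell/2}$, so the magnitude is at most $2^{\ell/2}L^\ell\leq L^{2\ell}$.

If more than half of the arguments of $M$ are set to $b\in\{\pm1\}$, what remains is a multilinear polynomial equal to $b$ on a cube, so it is the constant polynomial $b$. Thus an error at $x$ requires the number $Z$ of wrong values $\bP_i(x)$ to be at least $\ell/2$. This has probability at most
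\[
    2^{-\ell/2}\,\E[2^Z]\leq 2^{-\ell/2}(4/3)^\ell=(8/9)^{\ell/2}\leq 2^{-\ell/12}. \qedhere
\]
\end{proof}

Throughout the paper, $X_k$ denotes a sum of $k$ independent uniform signs. All our claims of sharpness come from the following example.

\begin{lemma}\label{parity}
Let $\chi$ be the parity of $k$ variables. For every $d\geq1$, there is a polynomial $P$ of degree at most $d$ with
\[
    \mu(P\neq\chi)\leq\Pr[|X_k|>d]\leq 2e^{-d^2/(2k)} .
\]
If $k\leq d^2/4$, then $\pdeg(\chi)\leq d$.
\end{lemma}
\begin{proof}
Parity is a function of $x_1+\dots+x_k$, and this sum takes at most $d+1$ values in $[-d,d]$. Interpolating at these values gives $P$, and the second inequality is Hoeffding's. For uniformly random $z$, the polynomial $\chi(z)P(x_1z_1,\dots,x_kz_k)$ is wrong at any given $x$ with probability $\mu(P\neq\chi)$. When $k\leq d^2/4$, this is at most $2e^{-2}<1/3$.
\end{proof}

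\section{Hilbert Functions on the Cube}\label{hilbert}

For an integer $r\geq0$, let $V_r$ be the space of polynomials of degree at most $r$ on the cube, and put $N_r=\dim V_r$. Thus $N_r$ is the number of sets $U\subset[n]$ with $|U|\leq r$. For $Y\subset\cube$, the \textbf{Hilbert function} $\HF(Y,r)$ is the dimension of the space of restrictions to $Y$ of elements of $V_r$. Equivalently, it is the codimension in $V_r$ of the polynomials vanishing on $Y$.

Nie and Wang \cite[Theorem 4.1]{nie-wang} proved the following inequality over finite fields using the FKG inequality, and noted that their argument applies to grids over any field. For the cube there is a short proof by averaging, which we include.

\begin{lemma}[Nie and Wang]\label{nie-wang}
For every $Y\subset\cube$, we have $\HF(Y,r)\geq\mu(Y)N_r$.
\end{lemma}
\begin{proof}
Choose a set $J$ of $N_r$ points whose evaluation functionals on $V_r$ are linearly independent. The space $V_r$ is preserved by changing signs of coordinates, so every translate $zJ$ under coordinatewise multiplication has the same property. Hence $\HF(Y,r)\geq|Y\cap zJ|$ for all $z\in\cube$. The average of the right side over $z$ is $\mu(Y)N_r$.
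\end{proof}

When the set is the support of a polynomial, applying the lemma to its complement gives a bound in the other direction.

\begin{corollary}\label{support-bound}
Let $R$ be a polynomial of degree at most $D$, and let $B$ be the set of points of the cube where $R\neq0$. Then
\[
    \HF(B,r)\leq\mu(B)N_{r+D}.
\]
\end{corollary}
\begin{proof}
The kernel of multiplication by $R$ on $V_r$ consists of the polynomials vanishing on $B$, so $\HF(B,r)=\dim(RV_r)$. Every element of $RV_r$ lies in $V_{r+D}$ and vanishes on the complement $Y$ of $B$. By Lemma \ref{nie-wang},
\[
    \dim(RV_r)\leq N_{r+D}-\HF(Y,r+D)\leq(1-\mu(Y))N_{r+D}. \qedhere
\]
\end{proof}

\section{A Bound via Hilbert--Schmidt Norms}\label{hilbert-schmidt}

We now study a bounded function which agrees with one polynomial on most of the cube. Our goal is

\begin{theorem}\label{single}
Let $f:\cube\to[-1,1]$, let $P$ be a real polynomial of degree at most $d$, and put $\eta=\mu(f\neq P)$. Then for all integers $k\geq1$ and $m>d$,
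\[
    \W^{\geq k}(f)\sum_{j=d+1}^{m}(j-d)\Pr[X_k=j]\leq 2m\eta .
\]
\end{theorem}

The proof rests on the next lemma, in which $f$ and $P$ are as in the theorem and $B$ is the set where they differ.

\begin{lemma}\label{block}
Let $\A$ and $\A'$ be families of subsets of $[n]$ such that $|U\triangle U'|>d$ for all $U\in\A$ and $U'\in\A'$. Then
\[
    \sum_{U\in\A}\sum_{U'\in\A'}\widehat f(U\triangle U')^2\leq|B| .
\]
\end{lemma}
\begin{proof}
Let $V$ and $V'$ be the spans of the monomials indexed by $\A$ and $\A'$. Define $T:V\to V'$ by letting $Tg$ be the orthogonal projection of $fg$ onto $V'$. The entries of $T$ in the monomial bases are $\langle f\chi_U,\chi_{U'}\rangle=\widehat f(U\triangle U')$. So the sum to be bounded is the squared Hilbert--Schmidt norm of $T$, which is the sum of the squares of its singular values.

As $|f|\leq1$, each singular value is at most $1$. Now suppose $g\in V$ vanishes on $B$. Then $fg=Pg$ on the whole cube. The product $Pg$ is a combination of monomials $\chi_{U\triangle S}$ with $U\in\A$ and $|S|\leq d$, and by hypothesis none of these is indexed by a member of $\A'$. Therefore $Tg=0$. Vanishing on $B$ imposes at most $|B|$ linear conditions, so $T$ has at most $|B|$ nonzero singular values.
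\end{proof}

To obtain a bound which does not depend on $n$, we define the families by the size of a set modulo $4m$.

\begin{proof}[Proof of Theorem \ref{single}]
For an integer $y$, let $\tau(y)$ be the distance from $y$ to $4m\Z$, and put
\[
    \varphi(y)=\max(\tau(y)-d,\,0).
\]
Let $I$ be the arc $\{0,1,\dots,2m-d-1\}$ in $\Z/4m\Z$. For $u\in\Z/4m\Z$, define
\[
    \A_u=\{U: |U|+u\in I\},\qquad \A'_u=\{U': |U'|+u\in I+2m\}.
\]
The arcs $I$ and $I+2m$ are at distance $d+1$ from each other on both sides. So for $U\in\A_u$ and $U'\in\A'_u$, we have $|U\triangle U'|\geq\bigl||U'|-|U|\bigr|>d$, and Lemma \ref{block} applies.

Fix $U$ and $U'$, and let $y=|U'|-|U|$. The number of $u$ with $U\in\A_u$ and $U'\in\A'_u$ is the size of the intersection of $I$ with $I+2m-y$. Since $I$ covers at most half of the circle and $\tau(2m-y)=2m-\tau(y)$, this number is
\[
    \max\bigl(2m-d-\tau(2m-y),\,0\bigr)=\varphi(y).
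\]
Summing Lemma \ref{block} over $u$ and writing $U'=U\triangle S$, we get
\[
    \sum_S\widehat f(S)^2\sum_U\varphi\bigl(|U\triangle S|-|U|\bigr)\leq 4m|B| .
\]
For uniformly random $U$, the difference $|U\triangle S|-|U|$ is distributed as $X_{|S|}$. After dividing by $2^n$, the inequality becomes
\begin{equation}\label{walk}
    \sum_S\widehat f(S)^2\,\E\,\varphi(X_{|S|})\leq 4m\eta .
\end{equation}

It remains to bound $\E\,\varphi(X_s)$ from below when $s\geq k$. For any integer $y$ and any $j$ with $d<j\leq m$, the triangle inequality for $\tau$ gives
\[
    \varphi(y+j)+\varphi(y-j)\geq\tau(y+j)+\tau(y-j)-2d\geq\tau(2j)-2d=2(j-d).
\]
We condition on the sum $y$ of the first $s-k$ signs in $X_s$. Because $X_k$ is symmetric and $\varphi\geq0$, we find
\[
    \E\,\varphi(X_s)\geq 2\sum_{j=d+1}^m(j-d)\Pr[X_k=j].
\]
Inserting this into \eqref{walk} and dropping the terms with $|S|<k$ proves the theorem.
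\end{proof}

The following form is easier to apply.

\begin{corollary}\label{explicit}
In the setting of Theorem \ref{single}, if $d\geq1$ and $k\geq3d$, then
\[
    \W^{\geq k}(f)\leq 2^{7+9d^2/k}\,\eta .
\]
\end{corollary}
\begin{proof}
Let $H$ be the binary entropy function. We have $\binom ki\geq(2k)^{-1/2}2^{kH(i/k)}$ for $0\leq i\leq k$ by \cite[Chapter 10, Lemma 7]{ms}, and $H(p)\geq4p(1-p)$ for $0\leq p\leq 1$. Hence
\[
    \Pr[X_k=j]\geq(2k)^{-1/2}\,2^{-j^2/k}
\]
whenever $|j|\leq k$ and $j\equiv k\pmod 2$. Take $m=3d$ in Theorem \ref{single}. At least $d/2$ integers $j\in[2d,3d]$ have the parity of $k$, and each of them has $j-d\geq d$. This gives
\[
    \W^{\geq k}(f)\leq\frac{12\sqrt{2k}}{d}\,2^{9d^2/k}\,\eta .
\]
If $k\leq8d^2$, the fraction is at most $48$ and we are done. If $k>8d^2$, then $\W^{\geq k}(f)\leq\W^{\geq8d^2}(f)\leq48\cdot2^{9/8}\eta\leq2^7\eta$.
\end{proof}

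By Lemma \ref{parity}, the factor in front of $\eta$ must be at least $\frac12e^{d^2/(2k)}$, so the corollary has the correct form. Exact agreement with the polynomial can be relaxed to closeness in measure.

\begin{corollary}[Approximation in measure]\label{measure}
Let $f:\cube\to[-1,1]$, and let $P$ be a polynomial of degree at most $d$, where $d\geq1$. Then there is a polynomial $Q$ of degree less than $9d^2$ such that
\[
    \E_\mu\bigl[(f-Q)^2\bigr]\leq2^{11}\,\E_\mu\bigl[\min\bigl(1,(f-P)^2\bigr)\bigr].
\]
\end{corollary}
\begin{proof}
Let $B$ be the set where $|f-P|>1$. Let $g$ equal $f$ on $B$ and $P$ elsewhere, so that $|g|\leq2$. The expectation on the right is $\mu(B)+\|f-g\|^2$. Corollary \ref{explicit}, applied to $g/2$ and $P/2$ with $k=9d^2$, gives $\W^{\geq k}(g)\leq2^{10}\mu(B)$. Thus
\[
    \W^{\geq k}(f)\leq2\W^{\geq k}(g)+2\|f-g\|^2\leq2^{11}\bigl(\mu(B)+\|f-g\|^2\bigr),
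\]
and we take $Q$ to be the part of $f$ of degree less than $k$.
\end{proof}

Again, parity shows that the degree of $Q$ must be allowed to be of order $d^2$.

The uniform measure is not essential. On a product of finite probability spaces, every function has an Efron--Stein decomposition $f=\sum_Sf_S$, where $f_S$ depends only on the coordinates in $S$ and has mean zero in each of them \cite[Section 8.3]{odonnell}. We say that a function has degree at most $d$ if it is a sum of functions of at most $d$ coordinates. A standard symmetrization reduces this setting to the cube.

\begin{proposition}\label{product}
Let $f$ be a function from a product of $n$ finite probability spaces to $[-1,1]$. Suppose it differs with probability $\eta$ from a function $P$ of degree at most $d$, where $d\geq1$. Then for $k\geq3d$,
\[
    \sum_{|S|\geq2k}\E[f_S^2]\leq2^{8+9d^2/k}\,\eta .
\]
\end{proposition}
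\begin{proof}
Draw $x$ and $y$ independently from the product space. For $z\in\cube$, let $w^z$ have $i$th coordinate $x_i$ if $z_i=1$ and $y_i$ otherwise. Put $G(z)=f(w^z)$. The function $z\mapsto P(w^z)$ has degree at most $d$, and on average over $x$ and $y$ it differs from $G$ on a fraction $\eta$ of the cube. So $\E\,\W^{\geq k}(G)\leq2^{7+9d^2/k}\eta$ by Corollary \ref{explicit}.

On the other hand,
\[
    \widehat G(T)=\sum_{S\supset T}2^{-|S|}\sum_{u\in\{\pm1\}^S}\chi_T(u)f_S(w^u).
\]
As functions of $(x,y)$, the terms $f_S(w^u)$ are pairwise orthogonal, since they depend on different sets of independent variables and have mean zero in each variable. Hence $\E\,\widehat G(T)^2=\sum_{S\supset T}2^{-|S|}\E[f_S^2]$. If $|S|\geq2k$, then at least half of the subsets of $S$ have size at least $k$. Summing over $|T|\geq k$ gives the result.
\end{proof}

\section{Fourier Tails}\label{tails}

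We return to probabilistic polynomials. Repeating a probabilistic polynomial $\ell$ times makes its error exponentially small in $\ell$, while the loss in Corollary \ref{explicit} is exponential in $\ell^2d^2/k$. The first effect wins as long as $\ell$ is a small multiple of $k/d^2$.

\begin{theorem}\label{main}
Let $f:\cube\to\{\pm1\}$ have $\pdeg(f)\leq d$, where $d\geq1$. Then for every integer $k\geq0$,
\[
    \W^{\geq k}(f)\leq132\exp\left(-\frac{k}{7500\,d^2}\right).
\]
\end{theorem}
\begin{proof}
Put $\ell=\lfloor k/(216d^2)\rfloor$. If $\ell=0$, the right side exceeds $1$ and there is nothing to prove. Otherwise, Lemma \ref{error-reduction} and averaging give a polynomial $P$ of degree at most $\ell d$ with $\mu(P\neq f)\leq2^{-\ell/12}$. We have $k\geq3\ell d$ and $9(\ell d)^2/k\leq\ell/24$. So by Corollary \ref{explicit},
\[
    \W^{\geq k}(f)\leq2^{7-\ell/24}\leq2^{7+1/24}\,2^{-k/(5184d^2)} .
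\]
Finally, $2^{7+1/24}<132$ and $5184/\ln2<7500$.
\end{proof}

In particular, all the moments of the spectrum are controlled. Writing $A=7500d^2$, for every integer $t\geq1$ we have
\begin{equation}\label{moments}
    \sum_S\binom{|S|}{t}\widehat f(S)^2
    \leq\frac1{t!}\int_0^\infty ty^{t-1}\cdot132e^{-y/A}\,dy
    =132A^t\leq(10^6d^2)^t .
\end{equation}

\begin{corollary}[Total influence]\label{influence}
If $\pdeg(f)\leq d$, where $d\geq1$, then $\Inf(f)\leq10^6d^2$. For every $d\geq 2$, there is such a function with $\Inf(f)=\lfloor d^2/4\rfloor$.
\end{corollary}
\begin{proof}
The upper bound is \eqref{moments} with $t=1$. The example is the parity of $\lfloor d^2/4\rfloor$ variables, by Lemma \ref{parity}.
\end{proof}

The next two corollaries follow from \eqref{moments} by arguments of Tal \cite{tal}, which we repeat. For a set $T$ of size $t\geq1$ and a function $g:\cube\to\{\pm1\}$, let
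\[
    \partial_Tg=\sum_{S\supset T}\widehat g(S)\chi_{S\setminus T}.
\]
Each value of $\partial_Tg$ is $2^{-t}$ times a sum of $2^t$ signs, so it is an integer multiple of $2^{1-t}$.

\begin{corollary}[Switching lemma]\label{switching}
Suppose $\pdeg(f)\leq d$, where $d\geq1$. Obtain $g$ from $f$ by independently leaving each variable free with probability $\rho$, and otherwise fixing it to a uniform sign. Then for every integer $t\geq1$,
\[
    \Pr[\deg g\geq t]\leq(C\rho d^2)^t,
\]
where $C=8\cdot10^6$.
\end{corollary}
\begin{proof}
We may assume $C\rho d^2\leq1$. If $g$ has degree exactly $s\geq1$, and $T$ is a set of size $s$ with $\widehat g(T)\neq0$, then $\partial_Tg$ is the constant $\widehat g(T)$. Hence $\widehat g(T)^2\geq4^{1-s}$. Let $J$ be the set of free variables. By Markov's inequality, the usual formula for the Fourier weights of a random restriction, and \eqref{moments},
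\begin{align*}
    \Pr[\deg g=s]
    &\leq4^{s-1}\,\E\sum_{|T|=s}\widehat g(T)^2
    =4^{s-1}\sum_S\widehat f(S)^2\Pr[|S\cap J|=s]\\
    &\leq4^{s-1}\rho^s\sum_S\binom{|S|}{s}\widehat f(S)^2
    \leq\frac14\left(\frac{C\rho d^2}{2}\right)^s .
\end{align*}
Summing over $s\geq t$ finishes the proof.
\end{proof}

\begin{corollary}[Fourier growth]\label{growth}
If $\pdeg(f)\leq d$, where $d\geq1$, then for every $t\geq1$,
\[
    \sum_{|T|=t}|\widehat f(T)|\leq(2\cdot10^6d^2)^t .
\]
\end{corollary}
\begin{proof}
Since the values of $\partial_Tf$ are multiples of $2^{1-t}$,
\[
    |\widehat f(T)|\leq\E_\mu|\partial_Tf|\leq2^{t-1}\|\partial_Tf\|^2=2^{t-1}\sum_{S\supset T}\widehat f(S)^2 .
\]
Now sum over $T$ and use \eqref{moments}.
\end{proof}

A distribution $\nu$ on the cube \textbf{fools} $f$ with error $\eps$ if $|\E_\nu f-\E_\mu f|\leq\eps$. Chattopadhyay, Hatami, Hosseini and Lovett \cite{chhl} proved the following. If a class of Boolean functions on $n$ variables is closed under restrictions, and its members satisfy $\sum_{|T|=t}|\widehat f(T)|\leq b^t$ for all $t$, where $b\geq1$, then it is fooled with error $\eps$ by an explicit generator with seed length $O(b^2\log(n/\eps)(\log\log n+\log(1/\eps)))$. Fixing variables does not increase probabilistic degree, so we get

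\begin{corollary}[Pseudorandom generators]
For $0<\eps<1/2$, the functions on $n$ variables with $\pdeg(f)\leq d$ are fooled with error $\eps$ by an explicit generator with seed length
\[
    O\bigl(d^4\log(n/\eps)(\log\log n+\log(1/\eps))\bigr).
\]
\end{corollary}

For circuits, we use the classical fact that a circuit of AND, OR and NOT gates of size $s\geq4$ and depth $h$ has a probabilistic polynomial of degree $(\log s)^{O(h)}$ and magnitude $\exp((\log s)^{O(h)})$. This is due to \cite{brs, tarui}, and it is stated in this form in \cite[Theorem 2]{hs}. Theorem \ref{main} then gives a new proof of a known result \cite{lmn, tal}.

\begin{corollary}[Linial, Mansour and Nisan; Tal]
If $f$ is computed by a circuit of size $s\geq4$ and depth $h$, then $\W^{\geq k}(f)\leq132\exp\bigl(-k/(\log s)^{O(h)}\bigr)$.
\end{corollary}

We note that the results of this section hold for probabilistic polynomials over any field $K$ of characteristic zero. Indeed, we can apply to the coefficients a $\mathbb Q$-linear map $K\to\mathbb Q$ which fixes $1$, and this preserves every correct value. They fail in each positive characteristic $p$. There, divisibility of the Hamming weight by $p$ is computed exactly in degree $p-1$, and it has total influence of order $n$ for fixed $p$.

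\section{Bounded Independence}\label{independence}

A distribution $\nu$ on the cube is \textbf{$k$-wise independent} if its marginal on any set of at most $k$ coordinates is uniform. For such a distribution, $\E_\nu Q=\E_\mu Q$ whenever $Q$ has degree at most $k$. To use this, we must correct a probabilistic polynomial at the points where it is large, without raising its degree much. We will multiply it by a truncation of the function constructed in the next lemma.

\begin{lemma}\label{cutoff}
Let $R$ be a polynomial of degree at most $D$, let $B$ be the set of points of the cube where $R\neq0$, and let $0<a\leq1$. Then there is a function $\psi$ which vanishes on $B$ and satisfies
\[
    \|1-\psi\|^2\leq e^{2aD}\mu(B),
    \qquad
    \W^{\geq t}(\psi)\leq e^{-a^2t/4}\quad\text{for all } t\geq0 .
\]
\end{lemma}
\begin{proof}
For $r\geq0$, let $\Pi_r$ be the orthogonal projection onto the space of elements of $V_r$ which vanish on $B$. For each set $U$ with $|U|\leq r$, define
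\[
    \psi_{r,U}=\chi_U\cdot\Pi_r(\chi_U).
\]
This function vanishes on $B$ and has norm at most $1$. Its Fourier coefficient at $S$ is zero unless $|U\triangle S|\leq r$. Also, the monomials $\chi_U$ with $|U|\leq r$ are an orthonormal basis of $V_r$. Taking the trace of $1-\Pi_r$ on $V_r$ and using Corollary \ref{support-bound}, we get
\begin{equation}\label{trace}
    \sum_{|U|\leq r}\|1-\psi_{r,U}\|^2
    =\sum_{|U|\leq r}\|\chi_U-\Pi_r(\chi_U)\|^2
    =\HF(B,r)\leq\mu(B)N_{r+D}.
\end{equation}

Put $\lambda=e^{-2a}$. Choose a random pair $(r,U)$ with $|U|\leq r$, giving each pair probability proportional to $\lambda^r$. The normalizing constant is
\[
    Z=\sum_{r\geq0}\lambda^rN_r=\frac{(1+\lambda)^n}{1-\lambda}.
\]
We let $\psi=\E\,\psi_{r,U}$, which vanishes on $B$. By convexity and \eqref{trace},
\[
    \|1-\psi\|^2\leq\frac{\mu(B)}{Z}\sum_{r\geq0}\lambda^rN_{r+D}\leq\lambda^{-D}\mu(B),
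\]
which is the first bound.

For the second, fix a set $S$. Summing first over $r$, we have
\begin{align*}
    \Pr[|U\triangle S|\leq r]
    &=\frac1{(1+\lambda)^n}\sum_U\lambda^{\max(|U|,\,|U\triangle S|)}\\
    &\leq\frac1{(1+\lambda)^n}\sum_U\lambda^{(|U|+|U\triangle S|)/2}
    =\left(\frac{2\sqrt\lambda}{1+\lambda}\right)^{|S|}.
\end{align*}
The last fraction equals $1/\cosh a$, which is at most $e^{-a^2/4}$ for $a\leq1$. So by the Cauchy--Schwarz inequality,
\[
    \widehat\psi(S)^2\leq e^{-a^2|S|/4}\;\E\,\widehat{\psi_{r,U}}(S)^2 .
\]
We sum over $|S|\geq t$ and recall that $\|\psi_{r,U}\|\leq1$.
\end{proof}

The rest of the argument follows Braverman \cite{braverman}, with $\psi$ in the place of the circuit that detects errors.

\begin{theorem}\label{fooling}
Suppose $f:\cube\to\{\pm1\}$ has a probabilistic polynomial of degree at most $d$ and magnitude at most $L$, where $d\geq1$ and $L\geq2$. Let $0<\eps<1$. There is an absolute constant $C$ such that every $k$-wise independent distribution with
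\[
    k\geq Cd^2\log L\,\log(2/\eps)
\]
fools $f$ with error $\eps$.
\end{theorem}
\begin{proof}
Set
\[
    \ell=\lceil24\log_2(16/\eps)\rceil,\qquad
    a=\frac1{140d},\qquad
    t=\lceil20a^{-2}\ell\ln L\rceil .
\]
For large enough $C$, we have $k\geq2(\ell d+t)$. Let $\nu$ be $k$-wise independent. By Lemma \ref{error-reduction} and averaging, there is a polynomial $P$ of degree at most $\ell d$, bounded by $L^{2\ell}$ on the cube, such that
\begin{equation}\label{two-errors}
    \mu(P\neq f)+\nu(P\neq f)\leq2\cdot2^{-\ell/12}.
\end{equation}

Apply Lemma \ref{cutoff} to $R=P^2-1$ with $D=2\ell d$. The set $B$ where $R\neq0$ is contained in the set where $P\neq f$, and $e^{2aD}=e^{\ell/35}\leq2^{\ell/24}$. We obtain a function $\psi$, vanishing wherever $P\neq\pm1$, such that
\[
    \|1-\psi\|^2\leq2\cdot2^{-\ell/24},
    \qquad
    \|\psi-\widetilde\psi\|^2\leq e^{-a^2t/4}\leq L^{-5\ell},
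\]
where $\widetilde\psi$ is the part of $\psi$ of degree less than $t$.

Now put $Q=(1-P)/2$ and $g=1-Q\widetilde\psi$, and let $F$ be the indicator function of the set where $P=1$. We have $g=1$ on this set, so $g^2=F+(g-F)^2$ everywhere. Moreover, $Q=1-F$ outside $B$ and $\psi=0$ on $B$, so $Q\psi=(1-F)\psi$ everywhere. It follows that
\[
    g-F=(1-F)(1-\psi)+Q(\psi-\widetilde\psi).
\]
As $|Q|\leq L^{2\ell}$, this gives
\[
    \|g-F\|^2\leq4\cdot2^{-\ell/24}+2L^{-\ell}\leq6\cdot2^{-\ell/24}.
\]
The polynomial $g^2$ has degree at most $k$, and therefore
\[
    \nu(P=1)\leq\E_\nu[g^2]=\E_\mu[g^2]\leq\mu(P=1)+6\cdot2^{-\ell/24}.
\]
Together with \eqref{two-errors}, we conclude that
\[
    \nu(f=1)\leq\mu(f=1)+8\cdot2^{-\ell/24}\leq\mu(f=1)+\frac\eps2 .
\]
The same argument applies to $-f$. Hence $|\nu(f=1)-\mu(f=1)|\leq\eps/2$, which says that $|\E_\nu f-\E_\mu f|\leq\eps$.
\end{proof}

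Using the probabilistic polynomials for circuits quoted in section \ref{tails}, we recover Braverman's theorem in the form given by Harsha and Srinivasan \cite{hs}, by a proof which makes no use of the switching lemma.

\begin{corollary}[Braverman; Tal; Harsha and Srinivasan]
Circuits of size $s\geq4$ and depth $h$ are fooled with error $\eps$ by $(\log s)^{O(h)}\log(2/\eps)$-wise independence.
\end{corollary}

We remark that the factor $d^2$ in Theorem \ref{fooling} reflects a real obstruction. By Lemma \ref{parity}, the parity of $\lfloor d^2/4\rfloor$ variables has probabilistic degree at most $d$, and it is not fooled by the uniform distribution on the inputs where it equals $1$, which is $(\lfloor d^2/4\rfloor-1)$-wise independent. The magnitude $L$ was used only to control the truncation of $\psi$, and our argument does not determine whether the factor $\log L$ is needed.

\end{document}
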